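\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\TS}{T_{\Sigma,\ell}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ord}{\operatorname{ord}_{\ell}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

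\begin{document}

\title[Indivisibility of class numbers: the exponent $3/4$]{Indivisibility of class numbers of imaginary quadratic fields: the exponent $3/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime $\ell\ge5$ and finitely many local conditions. We count the imaginary quadratic fields which satisfy these conditions and have class number prime to $\ell$. Kohnen--Ono and Beckwith obtained lower bounds of order $\sqrt X/\log X$ for such counts. We prove that if one such field exists, then the sum of $|D|^{-1/2}$ over their discriminants down to $-X$ is at least $X^{1/4-\epsilon}$ for all large $X$. Consequently the number of these fields is at least $X^{3/4-\epsilon}$ for a set of $X$ of lower logarithmic density greater than $1/3$, and the corresponding number of quadratic orders is at least $X^{3/4-\epsilon}$ for all large $X$. We give an application to rank $0$ twists of elliptic curves.
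\end{abstract}

\maketitle

\section{Introduction}

Let $h(D)$ be the class number of the imaginary quadratic order of discriminant $D$. Gauss determined the parity of $h(D)$ by genus theory, but its divisibility by an odd prime $\ell$ is still poorly understood. According to the \emph{Cohen--Lenstra heuristics} \cite{CL}, the proportion of negative fundamental discriminants with $\ell\nmid h(D)$ should be
$$
\prod_{n=1}^{\infty}\left(1-\ell^{-n}\right).
$$
For $\ell=3$, Davenport and Heilbronn \cite{DH} obtained a positive proportion, and Nakagawa and Horie \cite{NH} did so in the presence of local conditions.

For general $\ell$, Hartung \cite{Hartung} showed that there are infinitely many such $D$. Kohnen and Ono \cite{KO} applied Sturm's theorem to modular forms of weight $3/2$ and proved that, for $\ell\ge5$,
\begin{equation}\label{eq:KO}
\#\{-X\le D<0:\ D\text{ fundamental},\ \ell\nmid h(D)\}\gg\frac{\sqrt X}{\log X}.
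\end{equation}

Applications to elliptic curves call for fields in which certain primes decompose in a given way. Let $\Sigma=(S_0,S_+,S_-)$ be a triple of disjoint finite sets of primes. We write $\TS$ for the set of negative fundamental discriminants $D$ such that $\ell\nmid h(D)$ and the primes of $S_0$, $S_+$ and $S_-$ are respectively ramified, split and inert in $\Q(\sqrt D)$. We put
$$
\cN(X):=\#\{D\in\TS:\ |D|\le X\}.
$$
After earlier work of Bruinier \cite{Bruinier}, Wiles \cite{Wiles} proved the following existence theorem.

\begin{theorem*}[Wiles]
Suppose that the primes in $\Sigma$ are odd, and that
\begin{enumerate}
\item $p\not\equiv1\pmod\ell$ for $p\in S_0$,
\item $p\not\equiv-1\pmod\ell$ for $p\in S_+$,
\item $p\not\equiv1\pmod\ell$ for those $p\in S_-$ with $p\equiv3\pmod4$.
\end{enumerate}
Then $\TS$ is nonempty.
\end{theorem*}

Beckwith, Raum and Richter \cite{BRR} removed condition (2) in the case $S_0=S_-=\emptyset$. Beckwith \cite{Beckwith} quantified Wiles' theorem when $\ell$ does not occur in $\Sigma$. Her main theorem attaches to each prime $p$ in a set of positive density an element of $\TS$ which is divisible by $p$ and has size $O(p^2)$. This gives
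\begin{equation}\label{eq:Beckwith}
\cN(X)\gg\frac{\sqrt X}{\log X}
\qquad\text{and}\qquad
\sum_{\substack{D\in\TS\\|D|\le X}}\frac1{\sqrt{|D|}}\gg\log\log X.
\end{equation}
The exponent $1/2$ also appears in the recent extensions of \eqref{eq:KO} by Lecouturier and Maire \cite{LM} and by Ho\`ang \cite{Hoang}. It appears even when nonfundamental indices are counted. For a half-integral weight form which is nonzero modulo $\ell$, Bella\"iche, Green and Soundararajan \cite{BGS} obtain $\gg\sqrt X/\log\log X$ coefficients up to $X$ which are nonzero modulo $\ell$.

Our main theorem replaces $\log\log X$ in \eqref{eq:Beckwith} by a power of $X$. Its only hypothesis on $\Sigma$ is the necessary one, and the primes $2$ and $\ell$ may occur in $\Sigma$.

\begin{theorem}\label{thm:main}
Let $\ell\ge5$ be prime, and suppose that $\TS$ is nonempty, as it is under the hypotheses of Wiles' theorem. If $\epsilon>0$, then for all sufficiently large $X$ we have
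$$
\sum_{\substack{D\in\TS\\|D|\le X}}\frac1{\sqrt{|D|}}\ \ge\ X^{\frac14-\epsilon}.
$$
\end{theorem}

In particular $\limsup_{X\to\infty}\log\cN(X)/\log X\ge3/4$. The next result shows that such large values of $\cN(X)$ are frequent. Recall that the \emph{lower logarithmic density} of a set $\mathcal Y\subset[1,\infty)$ is $\liminf_{X\to\infty}(\log X)^{-1}\int_{\mathcal Y\cap[1,X]}dY/Y$.

\begin{corollary}\label{cor:fields}
Let $\ell$ and $\Sigma$ be as in Theorem \ref{thm:main}, and let $\frac12<\theta<\frac34$. Let $\mathcal Y$ be the set of $Y\ge1$ for which
$$
\cN(Y)\ge Y^{\theta}.
$$
Then the following are true:
\begin{enumerate}
\item The set $\mathcal Y$ meets $[X,X^2]$ for every sufficiently large $X$.
\item The lower logarithmic density of $\mathcal Y$ is at least $\frac1\theta-1$, and so exceeds $\frac13$.
\end{enumerate}
\end{corollary}

If we count all discriminants, fundamental or not, then the exponent $3/4$ holds for every large $X$.

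\begin{corollary}\label{cor:orders}
Let $\ell$ and $\Sigma$ be as in Theorem \ref{thm:main}. If $\epsilon>0$, then for all sufficiently large $X$ we have
$$
\#\{\Delta=Dt^2:\ D\in\TS,\ t\ge1,\ |\Delta|\le X,\ \ell\nmid h(\Delta)\}\ \ge\ X^{\frac34-\epsilon}.
$$
\end{corollary}

As in \cite{Beckwith}, a theorem of Frey turns these estimates into results on the quadratic twists $E_D$ of an elliptic curve.

\begin{corollary}\label{cor:twists}
Let $E/\Q$ be an elliptic curve with a rational point of prime order $\ell\ge5$ and with conductor $N_E$ prime to $2\ell$. Assume that at each $p\mid N_E$ the reduction is split multiplicative and $p\not\equiv-1\pmod\ell$. Assume also that there is a negative fundamental discriminant $D_0$ with $\ell\nmid D_0h(D_0)$ such that every $p\mid N_E$ is inert in $\Q(\sqrt{D_0})$. Then the conclusions of Theorem \ref{thm:main} and Corollary \ref{cor:fields} hold with $\TS$ replaced by the set of negative fundamental discriminants $D$ for which
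$$
\operatorname{rk}E_D(\Q)=0\qquad\text{and}\qquad\operatorname{Sel}_\ell(E_D)=0.
$$
\end{corollary}

\begin{remark}
To our knowledge the exponent $3/4$ is new even without local conditions. The heuristics predict that the sum in Theorem \ref{thm:main} has order $X^{1/2}$, and we do not reach this. Nor do we improve the bound for $\cN(X)$ at \emph{every} $X$. The sum is at most $2\sqrt{\cN(X)}$, so at an individual $X$ the theorem gives only $\cN(X)\ge X^{1/2-\epsilon}$. Any exponent larger than $1/4$ in Theorem \ref{thm:main} would improve \eqref{eq:KO} by a power of $X$ for all large $X$.
\end{remark}

As in \cite{KO} and \cite{Beckwith}, we use Sturm's theorem to find indices of size about $d^2$ which are divisible by a given $d$. The difference is that we find about $\sqrt d$ of them, in place of one. For $d=BC$ with $B$ and $C$ of similar size, the expansions at the cusps of a suitable form of level $d$ fit into a matrix with about $B$ rows and $C$ columns. Sturm's theorem, applied to an $r\times r$ minor which is nonzero modulo $\ell$, produces $\gg r$ indices at once. The difficulty is to find a large nonzero minor. We argue by contradiction. If $\TS$ is thin, then the matrix is sparse modulo $\ell$, and a combination of its Hecke translates has a large submatrix which is diagonal up to higher order terms. This allows us to enlarge $B$ and $C$ one prime at a time, until we have found more indices than a thin set can supply.

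In Section 2 we construct the modular forms that we need from Zagier's Eisenstein series. Section 3 contains the proofs of the theorem and its corollaries, and Section 4 contains two examples.

\section{Modular Forms from Hurwitz Class Numbers}

\subsection{Notation and Zagier's Series}
We fix $\ell$, $\Sigma$ and a discriminant $D_0\in\TS$, and we put $n_0:=|D_0|$. A rational number $\nu$ is called \emph{good} if $\nu>0$ and the discriminant of $\Q(\sqrt{-\nu})$ lies in $\TS$. This property is unchanged when $\nu$ is multiplied by a nonzero rational square.

Write $e(z):=e^{2\pi iz}$ and $q^\nu:=e(\nu z)$. Let $\cO\subset\overline\Q\subset\mathbb C$ be the valuation ring of a place above $\ell$. Suppose that $F=\sum_{\nu\ge0}c(\nu)q^\nu$ has coefficients in $\cO$ and rational exponents with bounded denominators. The \emph{$\ell$-support} of $F$ is the set of $\nu$ for which $c(\nu)$ is a unit. We let $\ord(F)$ be its least element, or $\infty$ if it is empty. The function $\ord$ is additive on products.

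Let $\Theta(z):=\sum_{n\in\Z}q^{n^2}$. For $\gamma\in\Gamma_0(4)$ with bottom row $(c,\delta)$, we have
$$
j(\gamma,z):=\frac{\Theta(\gamma z)}{\Theta(z)}=\leg c\delta\epsilon_\delta^{-1}(cz+\delta)^{1/2}
$$
in the notation of Shimura \cite{Shimura}. In weight $w\in\frac12\Z$ we put $F|\gamma:=j(\gamma,z)^{-2w}F(\gamma z)$. This is a right action which is compatible with products. In weight $3/2$ we also put
$$
F\|\xi:=(cz+\delta)^{-3/2}F(\xi z)
$$
for any integer matrix $\xi$ with positive determinant and bottom row $(c,\delta)$. Then $(F\|\xi)\|\xi'$ agrees with $F\|\xi\xi'$, and $F|\gamma$ agrees with $F\|\gamma$, up to fourth roots of unity which do not depend on $F$.

We recall how this action interacts with translations. Put $\tau_t:=\mat1t01$. Let $\gamma\in\Gamma_0(4m^2)$ have bottom row $(c,\delta)$, and let $t\in\frac1m\Z$. Then $\gamma':=\tau_t\gamma\tau_{-\delta^2t}$ lies in $\Gamma_0(4m^2)$ and has bottom row $(c,\delta')$, where $\delta'=\delta-c\delta^2t$. If $c=4m^2c_0$, then $\delta'\equiv\delta\pmod{4mc_0}$, so that $j(\gamma',z+\delta^2t)=j(\gamma,z)$. Hence
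\begin{equation}\label{eq:translate}
F(z+t)\big|\gamma=(F|\gamma')(z+\delta^2t).
\end{equation}

If $-n=Dt^2$ with $D<0$ fundamental, the Hurwitz class number is
\begin{equation}\label{eq:hurwitz}
H(n)=\frac{h(D)}{w(D)}\sum_{b\mid t}\mu(b)\leg Db\sigma_1(t/b),
\end{equation}
where $w(D)\in\{1,2,3\}$ is half the number of roots of unity in $\Q(\sqrt D)$. For other positive $n$ we set $H(n)=0$. A standard consequence of \eqref{eq:hurwitz} is that for odd primes $p$ and positive integers $n$,
\begin{equation}\label{eq:hecke}
H(p^2n)+\leg{-n}pH(n)+pH(n/p^2)=(p+1)H(n).
\end{equation}
The left side is the formula for the Hecke operator $T(p^2)$ in weight $3/2$.

\begin{theorem}[Zagier \cite{Zagier}]\label{thm:zagier}
There are functions $b_n(y)$ of $y=\operatorname{Im}z$ such that
$$
\mathcal H(z):=-\frac1{12}+\sum_{n\ge1}H(n)q^n+\sum_{n\in\Z}b_n(y)q^{-n^2}
$$
satisfies $\mathcal H|\gamma=\mathcal H$ in weight $3/2$ for all $\gamma\in\Gamma_0(4)$.
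\end{theorem}

\subsection{Imposing the Local Conditions}
The following is a variant of the sieving lemma in \cite[\S2.2]{Beckwith}. As there, an inert prime removes the nonholomorphic part of $\mathcal H$.

\begin{lemma}\label{lem:sieve}
There is an integer $N$ divisible by $4$ and a form $f\in M_{3/2}(\Gamma_0(N))$ with coefficients in $\cO$ such that:
\begin{enumerate}
\item the $\ell$-support of $f$ contains $n_0$ and consists of good numbers,
\item $f|T(p^2)=(p+1)f$ for all primes $p\nmid N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an odd prime $p_0$ which is inert in $\Q(\sqrt{D_0})$. Let $M$ be $8n_0p_0$ times the product of the primes in $\Sigma$, and put $N:=4M^2$. Let $\mathcal A$ be the set of integers congruent modulo $M$ to $n_0u^2$ for some $u$ prime to $M$. If $n\in\mathcal A$, then $n/n_0$ is a square in $\Z_p^\times$ for $p=p_0$ and for every $p$ in $\Sigma$. In particular $\mathcal A$ contains no integer $-t^2$, and $\Q(\sqrt{-n})$ satisfies the local conditions for positive $n\in\mathcal A$. Define
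$$
f:=\sum_{n\in\mathcal A,\ n>0}H(n)q^n.
$$
Then (1) follows from \eqref{eq:hurwitz}, because $\ell\ge5$.

The indicator function of $\mathcal A$ has the form $\sum_{i\bmod M}\lambda_ie(in/M)$, with $\lambda_{u^2i}=\lambda_i$ for $u$ prime to $M$. Therefore $f=\sum_i\lambda_i\mathcal H(z+i/M)$, and \eqref{eq:translate} shows that $f$ is invariant under $\Gamma_0(N)$. Its coefficients grow polynomially, so it is holomorphic at the cusps. For $p\nmid N$ we have $n\in\mathcal A$ if and only if $p^2n\in\mathcal A$, so (2) follows from \eqref{eq:hecke}.
\end{proof}

From now on $f$ and $N$ are fixed, and $d$ denotes a squarefree positive integer prime to $\ell N$. Let $U(m)$ be the operator $\sum c(n)q^n\mapsto\sum c(mn)q^n$. We define
$$
g_d=\sum_{n\ge1}c_d(n)q^n:=f\,\Big|\prod_{p\mid d}\big(U(p^2)-p\big).
$$
These forms are analogues of the Eisenstein series of Gross \cite{Gross}.

\begin{lemma}\label{lem:gd}
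We have $g_d\in M_{3/2}(\Gamma_0(Nd))$. Moreover, the following are true:
\begin{enumerate}
\item If $p\nmid\ell Nd$ is prime, then the trace of $g_{dp}$ from $\Gamma_0(Ndp)$ to $\Gamma_0(Nd)$ is zero, and
$$
c_{dp}(n)=\left(1-\leg{-n}p\right)c_d(n)\qquad\text{for }p\nmid n.
$$
\item For $\gamma\in\Gamma_0(N)$, the form $g_d|\gamma$ has coefficients in $\cO$, and its $\ell$-support consists of good numbers.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\nmid\ell Nd$. We use the description of the Hecke operators in \cite[\S1]{Shimura}. For $G$ of level $Nd$, we have $G|T(p^2)=\sum_{\mathfrak c}G_{\mathfrak c}$, where $\mathfrak c$ runs over the $p^2+p$ cosets in a double coset. The group $\Gamma_0(Nd)$ permutes these cosets transitively, and $G_{\mathfrak c}|\gamma=G_{\mathfrak c\gamma}$. The form $G|U(p^2)$ is the sum over a subset of $p^2$ cosets. This subset is stable under $\Gamma_0(Ndp)$, since $U(p^2)$ is the Hecke operator at level $Ndp$. The first assertion follows by induction on the number of prime factors of $d$.

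The trace of $G|U(p^2)$ is a sum of $p^2(p+1)$ terms $G_{\mathfrak c}$, and by transitivity each coset occurs equally often. So this trace is $p\,G|T(p^2)$. Operators at different primes commute, and therefore $g_d|T(p^2)=(p+1)g_d$. Thus the trace of $g_{dp}=g_d|U(p^2)-pg_d$ is $p(p+1)g_d-p(p+1)g_d=0$. The same eigenvalue relation gives the formula for $c_{dp}(n)=c_d(p^2n)-pc_d(n)$. This proves (1).

For (2), note that $g_d$ is an $\cO$-linear combination of forms $f\|\xi$, where $\xi=\mat1x0{b^2}$ and $b\mid d$. Write $\xi\gamma=\gamma_1\mat A{x'}0{A'}$, with $\gamma_1\in\SL_2(\Z)$, $A>0$ and $AA'=b^2$. The lower left entry of $\xi\gamma$ is divisible by $N$, and $A$ is prime to $N$, so $\gamma_1\in\Gamma_0(N)$. Hence $(f\|\xi)|\gamma$ is a unit multiple of $f((Az+x')/A')$. Its $\ell$-support is that of $f$ multiplied by the square $A/A'=(A/b)^2$.
\end{proof}

\subsection{Expansions at the Cusps}
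The bottom row identifies $\Gamma_0(Nd)\backslash\Gamma_0(N)$ with $\mathbb P^1(\Z/d\Z)$. Let $\gamma_x$ represent the coset corresponding to $x$. Let $\cV_d=\bigotimes_{p\mid d}\cV_p$ be the module of functions $\mathbb P^1(\Z/d\Z)\to\cO$, with the right action defined by $\varphi^\gamma(x\gamma)=\varphi(x)$. For $\varphi\in\cV_d$ we put
$$
\Phi_d(\varphi):=\sum_x\varphi(x)\,g_d|\gamma_x.
$$
Then
\begin{equation}\label{eq:equivariant}
\Phi_d(\varphi)|\gamma=\Phi_d(\varphi^\gamma)\qquad(\gamma\in\Gamma_0(N)).
\end{equation}
In particular $\Phi_d(\varphi)$ is a modular form on $\Gamma(Nd)$ with exponents in $\frac1d\Z$. By Lemma \ref{lem:gd}, its coefficients lie in $\cO$ and its $\ell$-support consists of good numbers.

Let $\delta_p\in\cV_p$ be the indicator function of $\infty:=(0:1)$. For $u\in\Z/p\Z$, define $\varepsilon_{p,u}\in\cV_p$ by
$$
\varepsilon_{p,u}(1:t)=e(-ut/p),\qquad\varepsilon_{p,u}(\infty)=0.
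$$
These $p+1$ functions form an $\cO$-basis of $\cV_p$. Their tensor products form the \emph{standard basis} of $\cV_d$. We call a standard basis vector \emph{regular} if it equals $\bigotimes_{p\mid d}\varepsilon_{p,u_p}$ with every $u_p\ne0$. For $d=1$ the single basis vector is regular. We have
\begin{equation}\label{eq:action}
\varepsilon_{p,u}^{\tau_1}=e(u/p)\,\varepsilon_{p,u},
\qquad
\varepsilon_{p,u}^{\sigma}=\varepsilon_{p,u/t^2}\quad\text{if }\sigma\equiv\mat{t^{-1}}00t\pmod p.
\end{equation}
Finally, let $\psi_p$ be the image of $\varepsilon_{p,1}$ under $\mat0{-1}10$. Part (2) of the next lemma says that $\psi_p$ carries nonzero coefficients from one level to a higher one.

\begin{lemma}\label{lem:cusps}
Let $dm$ be squarefree and prime to $\ell N$.
\begin{enumerate}
\item Let $\varepsilon=\bigotimes_{p\mid d}\varepsilon_{p,u_p}$ be regular, and let $\psi\in\cV_m$. If $k/(dm)$ lies in the $\ell$-support of $\Phi_{dm}(\varepsilon\otimes\psi)$, then $dmk$ is a good integer and
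$$
k\equiv(dm/p)\,u_p\pmod p\qquad\text{for all }p\mid d.
$$
\item Suppose that $m=pp'$ is a product of two primes, neither of which is $-1$ modulo $\ell$. Let $\varphi\in\cV_d$. If $k/d$ lies in the $\ell$-support of $\Phi_d(\varphi)$ and
\begin{equation}\label{eq:inert}
\leg{-kd}p=\leg{-kd}{p'}=-1,
\end{equation}
then $k/d$ lies in the $\ell$-support of $\Phi_{dm}(\varphi\otimes\psi_p\otimes\psi_{p'})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The number $dmk$ is a square times the good number $k/(dm)$. The matrix $\tau_m$ fixes $\psi$ and multiplies $\varepsilon$ by $e(m\sum_pu_p/p)$. By \eqref{eq:equivariant} this factor equals $e(k/d)$, which gives the congruences.

(2) Averaging over the matrices $\tau_{di}$, $0\le i<m$, does not change the coefficient of $q^{k/d}$. These matrices fix $\varphi$. We have $\psi_p(\infty)=1$, and the values of $\psi_p$ sum to zero. So the averaging replaces $\psi_p$ by
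$$
\frac{p+1}p\,\delta_p-\frac1p\,\mathbf 1,
$$
where $\mathbf1$ is the constant function, and it does the same at $p'$. By the trace statement in Lemma \ref{lem:gd}, $\Phi_{dm}$ kills every tensor which has a factor $\mathbf1$. As $(p+1)(p'+1)/m$ is a unit, it is enough to consider $\Phi_{dm}(\varphi\otimes\delta_p\otimes\delta_{p'})$. Choose the representatives $\gamma_x$, for $x\in\mathbb P^1(\Z/d\Z)$, in $\Gamma(Nm^2)$. Then
$$
\Phi_{dm}(\varphi\otimes\delta_p\otimes\delta_{p'})-4\Phi_d(\varphi)=\sum_x\varphi(x)\,G|\gamma_x,
\qquad G:=g_{dm}-4g_d.
$$
It remains to show that the coefficient of $q^{k/d}$ in $G|\gamma$ is zero for every $\gamma\in\Gamma(Nm^2)$.

Apply \eqref{eq:translate} with $t=di/m$. The bottom rows of $\gamma$ and $\gamma'$ are congruent modulo $Ndm$, so $G|\gamma'=G|\gamma$. Also $G|\gamma$ has period $d$, and $\delta^2t-t\in d\Z$. Hence $G(z+t)|\gamma=(G|\gamma)(z+t)$. For a series $F$ with exponents in $\frac1d\Z$, the sum
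$$
F^{[k]}:=\frac1m\sum_{i=0}^{m-1}e(-ki/m)F(z+di/m)
$$
retains exactly the terms $q^{k'/d}$ with $k'\equiv k\pmod m$. We have just shown that $(G|\gamma)^{[k]}=G^{[k]}|\gamma$. If $dn\equiv k\pmod m$, then $\leg{-n}p=\leg{-n}{p'}=-1$, and Lemma \ref{lem:gd} gives $c_{dm}(n)=4c_d(n)$. Thus $G^{[k]}=0$, as required.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Its Corollaries}

\subsection{Sturm's Theorem and Conjugates}
We quote two results about holomorphic modular forms of integer weight. The second is the $q$-expansion principle \cite[VII, Corollaire 3.12]{DR}.

\begin{theorem}[Sturm \cite{Sturm}]\label{thm:sturm}
Let $F$ be a form of weight $w$ on a congruence subgroup $\Gamma$, with coefficients in $\cO$. If $\ord(F)<\infty$, then $\ord(F)\le\frac w{12}[\SL_2(\Z):\Gamma]$.
\end{theorem}

\begin{theorem}[Deligne--Rapoport]\label{thm:DR}
Let $F$ be a form on $\Gamma(L)$ with coefficients in $\cO$ and $\ord(F)<\infty$. Let $\gamma\in\Gamma_0(\ell^b)$, where $\ell^b$ is the exact power of $\ell$ dividing $L$. Then $F|\gamma$ has coefficients in $\cO$, and $\ord(F|\gamma)<\infty$.
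\end{theorem}

Here the slash is the usual one of integer weight, which agrees with ours on $\Gamma(4)$.

\begin{lemma}\label{lem:conjugate}
Suppose that $Nm\mid L$ and $\ell\nmid L/N$. Let $F$ be a form of integer weight $w$ on $\Gamma(L)$, with coefficients in $\cO$ and $\ord(F)<\infty$. Then every coset of $\Gamma(Nm)$ in $\Gamma(N)$ contains a matrix $\gamma$ with $\ord(F|\gamma)\le w(Nm)^3/12$.
\end{lemma}

\begin{proof}
The coset is a union of $t:=[\Gamma(Nm):\Gamma(L)]$ cosets of $\Gamma(L)$. The product of the corresponding forms $F|\gamma$ has weight $tw$ on $\Gamma(Nm)$. By Theorems \ref{thm:DR} and \ref{thm:sturm}, the $t$ numbers $\ord(F|\gamma)$ have sum at most $tw(Nm)^3/12$.
\end{proof}

\subsection{A Lemma on Matchings}
Our graphs may have multiple edges. A \emph{matching} is a set of edges no two of which share a vertex. It is \emph{induced} if no other edge joins two of its vertices.

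\begin{lemma}\label{lem:graph}
Let $X\ge2$, and let $Q\le X^2$ be a positive integer. Let $\cG$ be a bipartite graph whose $K$ edges are labelled by distinct integers in $[1,X]$, and suppose that $\cG$ has a matching of size $\mu\ge1$. Then there is a prime $a\nmid Q$ with
$$
a\ll\frac K\mu(\log X)^3,
$$
and a class $s$ modulo $a$, such that the graph formed by the edges with labels in this class has an induced matching of size $\gg\mu/(\log X)^3$. The implied constants are absolute.
\end{lemma}

\begin{proof}
We first pass to a nearly regular subgraph by the familiar device of deleting vertices of large degree. Put $\Lambda:=\lfloor\log_2X\rfloor+1$, so that $2^\Lambda>K$. Let $\cG_0:=\cG$. If $\cG_i$ has $K_i$ edges, obtain $\cG_{i+1}$ by deleting the vertices of degree greater than $\Delta_i:=2\Lambda K_i/\mu$. Each step deletes fewer than $\mu/\Lambda$ vertices, so an edge of the matching survives $\Lambda$ steps. Hence $K_{i+1}\ge K_i/2$ for some $i<\Lambda$. Put $\cG':=\cG_{i+1}$ and $\Delta:=\Delta_i$. Then $\cG'$ is an induced subgraph with degrees at most $\Delta$ and with at least $\mu\Delta/(4\Lambda)$ edges, and $1\le\Delta\le2\Lambda K/\mu$.

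Consider the $\lceil4\Delta\Lambda\rceil$ smallest primes not dividing $Q$. By Chebyshev's estimate they are $O(\Delta\Lambda^2)$. Say that a prime $a$ \emph{spoils} an edge of $\cG'$ if another edge of $\cG'$ shares a vertex with it and has the same label modulo $a$. An edge meets fewer than $2\Delta$ others, and a difference of two labels has fewer than $\Lambda$ prime factors. So each edge is spoiled by at most half of our primes, and one of these primes $a$ spoils at most half of the edges. Some class $s$ modulo $a$ then contains the labels of at least
$$
\frac{\mu\Delta}{8\Lambda a}\gg\frac\mu{\Lambda^3}
$$
unspoiled edges. These edges form a matching. Any other edge with label in the class $s$ which joined two of its vertices would lie in $\cG'$, and so $a$ would spoil one of them.
\end{proof}

\subsection{Adding Two Primes to the Level}
Let $\cK_d$ be the set of integers $k$ such that $k/d$ lies in the $\ell$-support of $\Phi_d(\varepsilon)$ for some regular $\varepsilon$. By Lemma \ref{lem:cusps}(1), such a $k$ is prime to $d$, and $kd$ is good. If $d=BC$, a \emph{$(B,C)$-transversal of height $v$} is a subset of $\cK_d\cap[1,dv]$ whose elements are pairwise incongruent modulo $B$, and also pairwise incongruent modulo $C$.

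Given $X\ge\ell N$, we put $\cL:=\log X$ and
$$
R(d):=\#\{1\le n\le X:\ n\text{ is good and }d\mid n\}.
$$
The next proposition is the main step of the proof. The height in its conclusion depends on $R(d)$, and not on the height in its hypothesis. This is what allows us to iterate it.

\begin{proposition}\label{prop:step}
Let $d=BC$ and $m=pp'$, where $p$ and $p'$ are primes which are not $-1$ modulo $\ell$, and $dm$ is squarefree and prime to $\ell N$. Suppose that $1\le v\le X/(dm)^2$, and that there is a $(B,C)$-transversal of height $v$ and size $\mu\ge1$ all of whose elements satisfy \eqref{eq:inert}. Let $Z$ be the total number of standard basis vectors of $\cV_B$ and of $\cV_C$ which are not regular.

Then there is a $(Bp,Cp')$-transversal of height $O\big((Nm)^3\cL^3R(d)/\mu\big)$ and of size at least
$$
\frac{\min(p,p')-1}4\left(\frac{c\mu}{\cL^3}-Z\right).
$$
Here $c>0$ and the implied constant are absolute.
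\end{proposition}

\begin{proof}
Write $\Phi:=\Phi_{dm}$, $\psi:=\psi_p\otimes\psi_{p'}$ and $L:=Ndm$.

\smallskip
\noindent\emph{Step 1: a sparse graph.}
We define a bipartite graph whose two sides are the regular vectors $\beta$ of $\cV_B$ and the regular vectors $\beta'$ of $\cV_C$. For each element $k/(dm)\le v$ of the $\ell$-support of $\Phi(\beta\otimes\beta'\otimes\psi)$, join $\beta$ to $\beta'$ by an edge labelled $k$. By Lemma \ref{lem:cusps}(1), a label determines its edge, and $dmk$ is a good integer not exceeding $X$. So there are at most $R(d)$ edges. By Lemma \ref{lem:cusps}(2), each element $k$ of the transversal gives an edge labelled $mk$. These edges form a matching of size $\mu$, by the congruences in Lemma \ref{lem:cusps}(1).

Lemma \ref{lem:graph} now provides a prime $a\nmid\ell L$, a class $s$ modulo $a$, and an induced matching $(\beta_i,\beta_i')_{1\le i\le r}$ among the edges with labels in that class, where
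\begin{equation}\label{eq:ar}
a\ll\cL^3R(d)/\mu,\qquad r\ge2c\mu/\cL^3.
\end{equation}

\smallskip
\noindent\emph{Step 2: Hecke translates.}
Choose $\sigma\in\SL_2(\Z)$ with $\sigma\equiv\mat{a^{-1}}00a\pmod L$, and put
$$
\xi_x:=\begin{pmatrix}1&Lx\\0&a\end{pmatrix}\quad(0\le x<a),
\qquad
\xi_a:=\sigma\begin{pmatrix}a&0\\0&1\end{pmatrix}.
$$
These matrices represent the orbits of $\SL_2(\Z)$, acting on the left, on the integer matrices of determinant $a$. All of them are congruent to $\xi_0$ modulo $L$. For $\varphi\in\cV_{dm}$ we have
\begin{equation}\label{eq:translates}
\begin{aligned}
\Phi(\varphi)\|\xi_x&=a^{-3/2}\,\Phi(\varphi)\Big(\frac{z+Lx}a\Big)\qquad(0\le x<a),\\
\Phi(\varphi)\|\xi_a&=\zeta\,\Phi(\varphi^\sigma)(az),
\end{aligned}
\end{equation}
where $\zeta^4=1$. The functions in the first line are modular forms on $\Gamma(aL)$. Indeed, the substitution $z\mapsto z/a$ changes the multiplier only by the character $\leg a\cdot$, which is trivial on $\Gamma(4a)$, and integer translations normalize $\Gamma(aL)$.

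Let $\gamma\in\Gamma(N)$, and put $\tilde\gamma:=\xi_0\gamma\xi_0^{-1}\in\SL_2(\Z/L\Z)$. There is a permutation $\pi$ of $\{0,\dots,a\}$ such that $\xi_x\gamma\xi_{\pi(x)}^{-1}\in\SL_2(\Z)$. Each of these matrices reduces to $\tilde\gamma$ modulo $L$, and so lies in $\Gamma(N)$. By \eqref{eq:equivariant},
\begin{equation}\label{eq:permute}
\big(\Phi(\varphi)\|\xi_x\big)\big|\gamma=\zeta_x\,\Phi(\varphi^{\tilde\gamma})\|\xi_{\pi(x)},
\end{equation}
where the fourth roots of unity $\zeta_x$ do not depend on $\varphi$.

\smallskip
\noindent\emph{Step 3: a nonzero determinant.}
Put $\lambda_x:=a^{1/2}e(-Nsx/a)$ for $0\le x<a$. By \eqref{eq:translates}, the sum $\sum_{x<a}\lambda_x\Phi(\varphi)\|\xi_x$ is obtained from $\Phi(\varphi)$ by retaining the terms $q^{k/(dm)}$ with $k\equiv s\pmod a$, and then replacing $z$ by $z/a$. Define
$$
F:=\det\Big(\sum_{x<a}\lambda_x\,\Phi(\beta_i\otimes\beta_j'\otimes\psi)\|\xi_x\Big)_{1\le i,j\le r}.
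$$
This is a modular form of weight $3r/2$ on $\Gamma(aL)$. Since the matching is induced, $\ord$ is at most $v/a$ on each diagonal entry, and is greater than $v/a$ on every other entry. The diagonal term of the determinant therefore has strictly smaller order than all other terms. Hence $\ord(F)<\infty$.

\smallskip
\noindent\emph{Step 4: conjugates of the determinant.}
Let $u$ and $u'$ be nonzero squares modulo $p$ and $p'$ respectively, and put $\eta:=\varepsilon_{p,u}\otimes\varepsilon_{p',u'}$. By \eqref{eq:action} and the definition of $\psi$, some element of $\SL_2(\Z/m\Z)$ takes $\psi$ to $\eta$. The map $\gamma\mapsto\tilde\gamma\bmod m$ sends $\Gamma(N)$ onto $\SL_2(\Z/m\Z)$ with kernel $\Gamma(Nm)$. Put $I:=(Nm)^3$. Applying Lemma \ref{lem:conjugate} to $F^2$ at level $aL$, we find $\gamma\in\Gamma(N)$ with
$$
\psi^{\tilde\gamma}=\eta\qquad\text{and}\qquad\ord(F|\gamma)\le rI/8.
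$$
By \eqref{eq:permute} there are $\lambda_0',\dots,\lambda_a'\in\cO$ such that
$$
F|\gamma=\det\Big(\sum_{x\le a}\lambda_x'\,\Phi\big(\beta_i^{\tilde\gamma}\otimes(\beta_j')^{\tilde\gamma}\otimes\eta\big)\|\xi_x\Big)_{1\le i,j\le r}.
$$
Let $\mathbf M$ be the matrix with entries $\sum_{x\le a}\lambda_x'\Phi(\beta\otimes\beta'\otimes\eta)\|\xi_x$, where $\beta$ and $\beta'$ run over the full standard bases of $\cV_B$ and $\cV_C$. Expand $\beta_i^{\tilde\gamma}$ and $(\beta_j')^{\tilde\gamma}$ in these bases. The Cauchy--Binet formula expresses $F|\gamma$ as an $\cO$-linear combination of the $r\times r$ minors of $\mathbf M$. Hence $\mathbf M$ has $r$ entries, in distinct rows and distinct columns, whose orders sum to at most $rI/8$. Orders are nonnegative, so at least $r/2$ of these entries have order at most $I/4$. At most $Z$ of them lie in a row or a column which is not regular.

We have thus found at least $r/2-Z$ regular vectors $\varepsilon=\beta\otimes\beta'\otimes\eta$, with distinct $\beta$ and distinct $\beta'$, such that $\ord(\Phi(\varepsilon)\|\xi_x)\le I/4$ for some $x$. By \eqref{eq:translates}, each of them satisfies
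\begin{equation}\label{eq:alternative}
\ord\Phi(\varepsilon)\le aI/4\qquad\text{or}\qquad\ord\Phi(\varepsilon^\sigma)\le aI/4.
\end{equation}

\smallskip
\noindent\emph{Step 5: the new transversal.}
Carry out Step 4 for $\frac12(\min(p,p')-1)$ pairs $(u,u')$, chosen so that the $u$ are distinct and the $u'$ are distinct. All the resulting vectors $\varepsilon$ have distinct components $\beta\otimes\varepsilon_{p,u}$ in $\cV_{Bp}$, and distinct components $\beta'\otimes\varepsilon_{p',u'}$ in $\cV_{Cp'}$. By \eqref{eq:action}, the vectors $\varepsilon^\sigma$ are regular and have the same property. One of the alternatives in \eqref{eq:alternative} holds for at least half of the vectors. Write the corresponding orders as $k/(dm)$. By the congruences in Lemma \ref{lem:cusps}(1), these integers $k$ form a $(Bp,Cp')$-transversal of height $aI/4$. The proposition now follows from \eqref{eq:ar}.
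\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Fix an integer $J\ge1$, put $b:=4J+13$, and let $P:=X^{1/b}$. Implied constants may now depend on $\ell$, $\Sigma$, $D_0$ and $J$. We will prove that for all sufficiently large $X$,
\begin{equation}\label{eq:goal}
R(1)>P^{3J-1}=X^{\frac{3J-1}{4J+13}}.
\end{equation}
This implies the theorem. Indeed, every good integer $n$ satisfies $4n=|D|t^2$ with $D\in\TS$ and $t\ge1$, so that
$$
R(1)\le2\sqrt X\sum_{\substack{D\in\TS\\|D|\le4X}}\frac1{\sqrt{|D|}},
$$
and the exponent in \eqref{eq:goal} tends to $3/4$ as $J\to\infty$.

We first secure a supply of inert primes, using a classical large sieve argument which goes back to Linnik. Let $\Pi\sim P/\log P$ be the number of primes in $(P,2P]$. Call a negative fundamental discriminant $D$ \emph{exceptional} if $|D|\le4X$ and fewer than $2\Pi/5$ of these primes are inert in $\Q(\sqrt D)$. For such $D$ we have $\sum_{P<p\le2P}\leg Dp\ge\Pi/5-O(1)$. The large sieve \cite[Theorem 7.13]{IK} gives
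$$
\sum_\chi\Big|\sum_{n\le Y}\alpha_n\chi(n)\Big|^2\ll(Q^2+Y)\sum_{n\le Y}|\alpha_n|^2,
$$
where $\chi$ runs over the primitive characters of conductor at most $Q$. Apply this to the expansion of $\big(\sum_{P<p\le2P}\chi(p)\big)^{2b}$, with $Q=4X$ and $Y=(2P)^{2b}\ll X^2$. Here $\sum|\alpha_n|^2\ll\Pi^{2b}$, so the number of exceptional discriminants is $\ll X^2\Pi^{-2b}\ll\cL^{2b}$.

Let $\cP$ be the set of primes in $(P,2P]$ which are not $-1$ modulo $\ell$ and which divide no exceptional discriminant. For large $X$ they do not divide $\ell N$. Since $\ell\ge5$, the set $\cP$ omits at most $(\frac14+o(1))\Pi$ primes of $(P,2P]$.

Suppose now that $X$ is large and that \eqref{eq:goal} fails. Put
$$
v_j:=X/(2P)^{4j+4}\asymp P^{4J+9-4j}.
$$
We claim that for $0\le j\le J$ there are coprime integers $B_j$ and $C_j$, each a product of $j$ distinct primes of $\cP$, such that with $d_j:=B_jC_j$ the following hold:
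\begin{enumerate}
\item[(a)] $R(d_j)\ll P^{3J-1-2j}\cL^{2j}$,
\item[(b)] there is a $(B_j,C_j)$-transversal $\mathcal M_j$ of height $v_j$ and size $\gg P^j\cL^{-3j}$.
\end{enumerate}
For $j=0$, statement (a) is our assumption, and we take $\mathcal M_0:=\{n_0\}$.

Assume the claim for some $j<J$, and write $d:=d_j$. Let $k\in\mathcal M_j$. We have $kd\le X$, and the discriminant of $\Q(\sqrt{-kd})$ is not exceptional. For $j=0$ this follows from the prime number theorem for arithmetic progressions, since the discriminant is $D_0$. For $j\ge1$ it holds because the discriminant is divisible by $d$, and so by a prime of $\cP$. Now $\frac25-\frac14>\frac18$, and $kd$ has $O(1)$ prime factors larger than $P$. Hence, among the ordered pairs $(p,p')$ of distinct primes of $\cP$ not dividing $d$, at least $\Pi^2/64$ satisfy \eqref{eq:inert}.

There are at most $\Pi^2$ pairs in all. By averaging over $k$, at least $\Pi^2/128$ pairs satisfy \eqref{eq:inert} for at least $|\mathcal M_j|/128$ values of $k$. An integer $n\le X$ has at most $b$ prime factors larger than $P$, so
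$$
\sum_{(p,p')}R(dpp')\le b^2R(d).
$$
Therefore one of these $\Pi^2/128$ pairs has $R(dpp')\ll R(d)\cL^2/P^2$. Choose such a pair, and put $B_{j+1}:=B_jp$ and $C_{j+1}:=C_jp'$. Then (a) holds for $j+1$.

Apply Proposition \ref{prop:step} to the elements of $\mathcal M_j$ which satisfy \eqref{eq:inert}. We have $1\le v_j\le X/(dpp')^2$, $\mu\gg P^j\cL^{-3j}$ and $Z\ll P^{j-1}$. We obtain a $(B_{j+1},C_{j+1})$-transversal of size $\gg P^{j+1}\cL^{-3j-3}$ and of height
$$
\ll P^6\cL^3\cdot\frac{P^{3J-1-2j}\cL^{2j}}{P^j\cL^{-3j}}
=P^{3J+5-3j}\cL^{5j+3}\ll v_{j+1}\,P^{j-J}\cL^{5j+3}.
$$
Since $j<J$, this height is at most $v_{j+1}$ for large $X$. This proves the claim.

Finally, each $k\in\mathcal M_J$ gives a good integer $kd_J\le X$ which is divisible by $d_J$. Thus
$$
P^J\cL^{-3J}\ll|\mathcal M_J|\le R(d_J)\ll P^{J-1}\cL^{2J},
$$
which is impossible for large $X$. This proves \eqref{eq:goal}, and the theorem. \qed

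\subsection{Proof of Corollary \ref{cor:fields}}
Fix $\kappa<\frac14$ with $\frac12+\kappa>\theta$ and $4\kappa>\theta$. By partial summation, the sum in Theorem \ref{thm:main} is at most $(1+\frac12\log X)\max_{1\le Y\le X}\cN(Y)/\sqrt Y$. So for each large $X$ there is a $Y$ with
\begin{equation}\label{eq:peak}
\cN(Y)\ge Y^{1/2}X^\kappa,\qquad X^{2\kappa}\le Y\le X.
\end{equation}
The lower bound on $Y$ comes from $\cN(Y)\le Y$.

For (1), apply \eqref{eq:peak} with $X^2$ in place of $X$. The resulting $Y\le X^2$ satisfies $\cN(Y)\ge Y^{1/2+\kappa}$, so it lies in $\mathcal Y$. If $Y<X$, then $\cN(X)\ge\cN(Y)\ge X^{4\kappa}$, so $X$ itself lies in $\mathcal Y$.

For (2), let $\mathcal S:=\{\log Y:Y\in\mathcal Y\}$, and put
$$
\delta:=\Big(\frac1\theta-1\Big)\frac{2\kappa}{1-2\kappa}<1,\qquad\rho:=2(\theta-\kappa)<1.
$$
Let $W(x)$ be $\delta x$ minus the measure of $\mathcal S\cap[0,x]$. We show that $W(x)\le O(\log x)$. The result then follows on letting $\kappa\to\frac14$.

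Choose $x_0$ so that \eqref{eq:peak} is available for $X\ge e^{x_0}$. Suppose first that $x\ge x_0$ and $x\notin\mathcal S$. By \eqref{eq:peak} there is $y\in[2\kappa x,x]$ with $\log\cN(e^y)\ge y/2+\kappa x$. Put $y':=(y/2+\kappa x)/\theta$. Then
$$
y'-y\ge\delta(x-y),
$$
because this inequality is linear in $y$ and holds at $y=2\kappa x$ and at $y=x$. As $\cN$ is nondecreasing, we have $[y,y']\subset\mathcal S$. Since $x\notin\mathcal S$, it follows that $y'<x$, that is, $y<\rho x$. It also follows that $W(x)\le W(y)$.

Now let $x\ge x_0$ be arbitrary. The function $W$ decreases on intervals contained in $\mathcal S$. If $[x_0,x]\subset\mathcal S$, then $W(x)\le W(x_0)$. Otherwise we apply the preceding paragraph to a point of $[x_0,x]\setminus\mathcal S$ within distance $1$ of the supremum of this set. This gives $W(x)\le W(y)+1$ for some $y<\rho x$. Iterating, we obtain $W(x)\le O(\log x)$. \qed

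\subsection{Proof of Corollary \ref{cor:orders}}
Let $D\in\TS$. For a prime $t$, the class number formula for orders shows that $h(Dt^2)$ divides $h(D)\big(t-\leg Dt\big)$. Since $\ell\ge5$, we have $\ell\nmid h(Dt^2)$ if $t=1$, or if $t$ is a prime congruent to $2$ modulo $\ell$. For $|D|\le X$, the number of such $t\le\sqrt{X/|D|}$ is $\gg\sqrt{X/|D|}/\log X$. We sum over $D$ and apply Theorem \ref{thm:main}. \qed

\subsection{Proof of Corollary \ref{cor:twists}}
We use the following special case of the main result of \cite{Frey}. Frey also requires the torsion point to lie outside the kernel of reduction modulo $\ell$. This is automatic here, because that kernel in $E(\Q_\ell)$ is torsion-free.

\begin{theorem}[Frey]\label{thm:frey}
Let $E$ be as in Corollary \ref{cor:twists}. Let $D$ be a negative fundamental discriminant prime to $\ell$ such that every $p\mid N_E$ is inert in $\Q(\sqrt D)$. Then $\operatorname{Sel}_\ell(E_D)=0$ if and only if $\ell\nmid h(D)$.
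\end{theorem}

Take $S_0=\emptyset$, place the primes dividing $N_E$ in $S_-$, and place $\ell$ in $S_+$ or $S_-$ according to its behavior in $\Q(\sqrt{D_0})$. Then $D_0\in\TS$. By Theorem \ref{thm:frey}, every $D\in\TS$ has $\operatorname{Sel}_\ell(E_D)=0$, and hence $\operatorname{rk}E_D(\Q)=0$. Now apply Theorem \ref{thm:main} and Corollary \ref{cor:fields}. \qed

\section{Examples}
In both examples the local conditions lie outside the range of Wiles' theorem, and a single small discriminant verifies our hypothesis.

\begin{example}
Let $\ell=7$, $S_+=\{2,13\}$, $S_-=\{5,7\}$ and $S_0=\emptyset$. Note that $13\equiv-1\pmod7$. The field $\Q(\sqrt{-23})$ satisfies these conditions and has class number $3$, so $-23\in\TS$. By Corollary \ref{cor:fields}, we have $\cN(Y)\ge Y^{0.74}$ on a set of lower logarithmic density at least $13/37$, and $\cN(Y)\ge Y^{0.6}$ on a set of lower logarithmic density at least $2/3$.
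\end{example}

\begin{example}
Let $E=X_0(11)$, with equation $y^2+y=x^3-x^2-10x-20$. The point $(5,5)$ has order $5$, and the reduction at $11$ is split multiplicative. The prime $11$ is $1$ modulo $5$ and $3$ modulo $4$, but it is inert in $\Q(\sqrt{-3})$, so we may take $D_0=-3$ in Corollary \ref{cor:twists}. For every $\epsilon>0$ we obtain
$$
\#\{-Y\le D<0:\ D\text{ fundamental},\ \operatorname{Sel}_5(E_D)=0\}\ge Y^{\frac34-\epsilon}
$$
for a set of $Y$ of lower logarithmic density greater than $1/3$. All of these twists have rank $0$.
\end{example}

\end{document}
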